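# Second-order transition in the fracture of fibrous materials: a proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bundle of fibres in which each rupture may set off its neighbours passes from a shredding to a catastrophic regime as the load grows. Simulations have indicated that this transition is of second order. We prove it on the triangular lattice, both for a single crack and for any density of nucleation sites. Below the critical load, crack sizes have an exponential tail. At the critical load there is no infinite crack, and the tail lies between two power laws. Above it, the percolation probability lies between two powers of the excess load. The proof covers a wide class of failure rules, however cooperative. In particular, the magnetization curve of the zero-temperature random-field Ising model on this lattice has no jump at any strength of Gaussian disorder. The exact values of the exponents are not obtained.

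## I. INTRODUCTION

When a disordered material breaks, each local failure makes further failures nearby more likely. This feedback can turn a gradual accumulation of damage into an abrupt collapse. A simulation can tell the two behaviours apart only up to the largest size simulated.

Fibre bundles have been a standard setting for such questions since Daniels [1]. Hansen and Hemmer [2] studied how their burst statistics depend on load sharing. Bernardes and Moreira [3] introduced a lattice bundle in which cracks spread by cascades. Menezes-Sobrinho, Moreira and Bernardes [4] simulated it under static load and found a catastrophic and a shredding regime. Their finite-size scaling indicated a second-order transition between them, with the exponents of ordinary percolation.

The same cascade appears in generalized epidemic processes [5] and in the zero-temperature random-field Ising model (RFIM). In three dimensions, strong cooperation between neighbours makes the simulated transition discontinuous [6]. Following Drossel and Dahmen [7], Grassberger [8] conjectured from simulations that two-dimensional models of this kind always behave like percolation. On the other hand, simulations of the triangular-lattice RFIM have been read as showing a nonzero critical disorder, below which the magnetization jumps [9]. Ding, Yang and Zhuang [10] leave the existence of such a global avalanche on $\mathbb Z^d$ open.

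The closest rigorous results concern epidemics without cooperation [11], a bootstrap rule that preserves the large-scale geometry of independent percolation [12], spin dynamics run for a finite time, and dependent percolation under abstract hypotheses [13]. The cascade presents further difficulties. It is directed, two cracks together can break what neither breaks alone, and no decay of correlations is available at the outset.

The purpose of this paper is to prove that the transition is sharp and of second order, with power-law bounds from both sides. This establishes the order of the transition reported in [4]. For a broad class of rules on the triangular lattice, it also proves the part of the conjecture of [8] that excludes a first-order transition.

## II. THE MODEL

Fibres occupy the sites $(a,b)=ae_1+be_2$ of the infinite triangular lattice, where $e_1,e_2$ are unit vectors at $60^\circ$. We call $b$ the row. The graph distance to the origin is $\max(|a|,|b|,|a+b|)$. The hexagon $\Lambda_n(x)$ and its rim $\partial\Lambda_n(x)$ consist of the sites at distance at most $n$ and exactly $n$ from $x$. We omit $x$ when it is the origin.

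In [4], at strain $\delta$ and temperature $t$, a tested fibre with $n_i$ unbroken neighbours fails with probability
$$
\min\Big\{1,\frac{\Gamma}{n_i+1}\Big\},\qquad \Gamma=\delta\, e^{(\delta^2-1)/t}. \tag{1}
$$
The regime is decided in the first load step, during which $\Gamma$ is constant. A fraction $q$ of the fibres is tested, and ruptures cause their neighbours to be tested.

The order of the tests is not fully specified in [4], and we fix it as follows. Each fibre is selected independently with probability $q$, and the selected fibres are tested in the intact bundle. Each rupture then gives one test to each unbroken neighbour, whose $n_i$ is lowered by one just before that test. Cascades continue after cracks merge. The initial test and the $j$th later test of a fibre therefore break it with probabilities
$$
p_0=q\Gamma/7,\qquad p_j=\min\{1,\Gamma/(7-j)\},\quad 1\le j\le 6. \tag{2}
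$$

As usual [14], we draw all outcomes in advance. Let $\theta_v\in\{0,\dots,6,\infty\}$ be the index of the first test that would break $v$. These thresholds are independent, with
$$
Q_k=P(\theta_v\le k)=1-\prod_{j=0}^k(1-p_j). \tag{3}
$$
Write $d_v(X)$ for the number of neighbours of $v$ in $X$. The fibre $v$ breaks once the broken set $X$ satisfies $d_v(X)\ge\theta_v$, and the final state does not depend on the order of the ruptures.

A *notch* is a set broken by hand at the start. A *crack* is a connected component of the final broken set. Every crack is produced by its own fibres, since no other broken fibre is adjacent to it. The case $q=0$ with a notch describes a single crack.

We allow any rule $p_0,\dots,p_6$, depending on $\Gamma$ in an open interval $I$, with the following properties.

- **(H1)** Each $Q_k$ is continuous and piecewise $C^1$, and $cQ_k(1-Q_k)\le Q_k'\le C$ on compact subintervals.
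- **(H2)** For some $\Gamma$, $Q_6<1/5$. For some $\Gamma$, a one-site notch has positive probability of producing an infinite crack.
- **(H3)** For every $\Gamma$, $p_1>0$ and $Q_4<1$, and either (a) the sequence $Q_0,\dots,Q_6$ is concave, or (b) $0<p_j<1$ for $1\le j\le6$.

Throughout, $c$ and $C$ are positive constants that never depend on a length.

The rule (2) has these properties on $I=(0,3)$ for every $q\in[0,1]$. If $k\ge1$ and $Q_k<1$, then $1-p_j\ge1/7$ for $j<k$, so $Q_k'\ge7^{-7}$. Also $Q_0'=q/7$. This gives (H1).

For (H2), note that $Q_6\to0$ as $\Gamma\to0$. Since $p_j\ge\Gamma/6$ for $j\ge1$, a crack dominates a bond percolation cluster of parameter $\Gamma/6$. The threshold of bond percolation on this lattice is $2\sin(\pi/18)<1/2$ [15].

Finally, (H3b) holds for $\Gamma<1$. Concavity means $(1-p_k)p_{k+1}\le p_k$ for $1\le k\le5$. This holds for $\Gamma\ge1$ because $(7-k-\Gamma)/(6-k)\le1$.

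The RFIM with unit coupling, Gaussian disorder $R>0$ and a field $\Gamma$ raised from $-\infty$ also qualifies. There $Q_k=\Phi((\Gamma+2k-6)/R)$, with $\Phi$ the normal distribution function, and (H3b) holds.

## III. RESULTS

Let $\mathcal C$ be the crack of a one-site notch at the origin, and let $\rho(\Gamma)=P(|\mathcal C|=\infty)$. When $p_0>0$, the density of fibres in infinite cracks of the unnotched bundle lies between $p_0\rho$ and $\rho$. Let $\pi(m,n)$ be the probability that the crack of the notch $\Lambda_m$ reaches $\partial\Lambda_n$.

**Theorem.** *Under (H1)–(H3) there are $\Gamma_c\in I$ and exponents $\alpha_1,\alpha_2,\beta_1,\beta_2\in(0,\infty)$ with the following properties.*

*(i) For each $\Gamma<\Gamma_c$, $P(|\mathcal C|\ge S)$ decays exponentially in $S$.*

*(ii) At $\Gamma_c$ we have $\rho=0$. For all $1\le m\le n$ and $S\ge1$,*
$$
c\Big(\frac mn\Big)^{\alpha_1}\le\pi(m,n)\le C\Big(\frac mn\Big)^{\alpha_2},\qquad cS^{-\alpha_1}\le P(|\mathcal C|\ge S)\le CS^{-\alpha_2/2}. \tag{4}
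$$

*(iii) For $\Gamma>\Gamma_c$ we have $\rho>0$. Near $\Gamma_c$,*
$$
c(\Gamma-\Gamma_c)^{\beta_1}\le\rho(\Gamma)\le C(\Gamma-\Gamma_c)^{\beta_2}. \tag{5}
$$
*The upper bound also holds for the density of the infinite crack, $\limsup_{|x|\to\infty}P(x\in\mathcal C\mid|\mathcal C|=\infty)$.*

*(iv) If $p_0>0$ on $I$, the fraction of broken fibres is continuous in $\Gamma$ throughout $I$.*

The rest of this section proves the theorem. An event is *increasing* if lowering thresholds preserves it. By the Harris inequality [16], increasing events are positively correlated, and so are decreasing events.

**Growth from a source.** For a finite set $\Omega$, let $\xi$ be the set that breaks when there is no notch and only fibres of $\Omega$ may break. Take a domain $D\subset\Omega$ and a source $A$. The *growth* $\langle A\rangle_D$ is obtained from $X=A$ by repeatedly adding any $v\in D$ that is adjacent to $X$ and has $d_v(X\cup\xi)\ge\theta_v$. Sites of $\xi$ always satisfy this inequality.

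A set *touches* $T$ if it meets $T$ or is adjacent to it. We write $A\to_DT$ for the increasing event that $\langle A\rangle_D$ touches $T$.

The growth increases with $A$, $D$ and $\Omega$, and contains the growth of each of its subsets. It is broken in the full bundle whenever $A$ is. For $D=\Omega$ and connected $A$, it is the crack of the notch $A$ when only $\Omega$ may break. Two further rules will be used.

*Exit rule.* If $D'\subset D$ and $\langle A\rangle_{D'}$ does not touch $D\setminus D'$, then $\langle A\rangle_{D'}=\langle A\rangle_D$.

*Cut rule.* If $Y$ meets every path in $A\cup D$ from $A$ to a site touching $T$, then $A\to_DT$ implies $Y\to_DT$.

The exit rule is immediate. For the cut rule, let $Z$ be the set reachable from $A$ by paths in $(A\cup D)\setminus Y$. A site of $D$ outside $Z\cup\langle Y\rangle_D$ has no neighbour in $Z$, so it cannot be added to this union. Hence $\langle A\rangle_D\subset Z\cup\langle Y\rangle_D$, and $Z$ does not touch $T$.

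**Cooperation between two sources.** The following lemma replaces the union bound of ordinary percolation. Its comparison of few and many points of contact follows the gluing arguments for slabs [17].

**Lemma 1.** *Let $A,B$ be disjoint finite connected sets outside $D$, and let $T$ be connected. There is $\kappa\in(0,1]$, depending only on $p_0,\dots,p_6$, such that*
$$
P(A\cup B\to_DT)\le P(A\to_DT)+P(B\to_DT)^\kappa. \tag{6}
$$
*If $D=\Omega$, then also*
$$
P(A\cup B\not\to_DT)\ge(1-Q_4)^2\,P(A\not\to_DT)\,P(B\not\to_DT). \tag{7}
$$

*Proof.* Put $U=\langle A\rangle_D$. Let $N$ be the set of sites of $D\setminus U$ adjacent to $U\setminus\xi$, and let $D'=D\setminus(U\cup N)$. Note that $N\cap\xi=\emptyset$.

To specify $\xi$ is to say that this set breaks using its own fibres and that every other fibre of $\Omega$ resists it. Given $\xi$, the thresholds in $\Omega\setminus\xi$ are therefore independent, each conditioned on $\theta_v>d_v(\xi)$. Conditioning also on $U$ raises these lower bounds on $N$, preserves independence outside $\xi\cup U$, and leaves the law on $D'\setminus\xi$ unchanged.

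Let $X\supset B$ be connected and disjoint from $U$, with $\langle X\rangle_{D'}=X$. Suppose that neither $U$ nor $X$ touches $T$. Let $J$ be the set of sites of $N\setminus X$ adjacent to $X\setminus\xi$. Let $G$ be the component of the complement of $U\cup X\cup J$ that contains $T$. The *gate* $F(X)$ is the set of sites of $J$ adjacent to $G$.

**A gate has at most two sites.** Indeed, each gate site is adjacent to the three disjoint connected sets $U,X,G$. Three such sites would give a $K_{3,3}$ minor of a planar lattice.

A site $v\in G\cap D$ cannot have neighbours in both $U\setminus\xi$ and $X\setminus\xi$. If it has a neighbour in $U\setminus\xi$, or none in $X$, then $d_v(U\cup X\cup\xi)=d_v(U\cup\xi)$. Otherwise it lies in $D'$, is adjacent to $X$, and has $d_v(U\cup X\cup\xi)=d_v(X\cup\xi)$. Since neither growth added $v$,
$$
d_v(U\cup X\cup\xi)<\theta_v\quad\text{for every }v\in G\cap D\text{ adjacent to }U\cup X. \tag{8}
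$$
The growth of $A\cup B$ can thus enter $G$, or touch $T$, only by adding a gate site.

*Proof of (6) under (H3b).* Let $\epsilon=\min(1/2,\,1-Q_6,\,p_1,\dots,p_6)$. Fix $\xi$ and a value of $U$ that does not touch $T$. Define
$$
X_0=\langle B\rangle_{D'},\qquad X_{i+1}=\langle X_i\cup F(X_i)\rangle_{D'}.
$$
Let $K$ be the first $i$ for which $X_i$ touches $T$, with $K=\infty$ if an empty gate occurs first. The gates are disjoint subsets of $N$. They and $K$ are functions of the thresholds in $D'\setminus\xi$.

If all sites of one gate have infinite threshold, then $A\cup B\not\to_DT$. Hence
$$
P(A\cup B\to_DT\mid\xi,U)\le E\big[(1-\epsilon^2)^K\big].
$$
Now keep the sets $U,N,D'$ fixed, but condition only on $\xi$. The law of $K$ is unchanged. If every gate site has $\theta_v=d_v(\xi)+1$, then by induction $\langle B\rangle_D$ contains every $X_i$. Hence
$$
P(B\to_DT\mid\xi)\ge E\big[\epsilon^{2K}\big].
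$$
Define $\kappa$ by $\epsilon^{2\kappa}=1-\epsilon^2$. Jensen's inequality bounds the first probability by $P(B\to_DT\mid\xi)^\kappa$. Averaging, with Jensen's inequality again, gives (6).

*Proof of (6) under (H3a).* We use a theorem of Mossel and Roch [18]. Let each element $v$ of a finite set become active once $f_v(\text{active set})$ reaches an independent threshold, uniform on $[0,1]$. Suppose that the $f_v$ take values in $[0,1]$, are increasing and submodular, and vanish on the empty set. Then the mean of any nonnegative increasing submodular function of the final set is submodular in the initial set.

Given $\xi$, the growth is such a process on $A\cup B\cup D$. For $v\in D\setminus\xi$ take
$$
f_v(X)=\frac{Q_{d_v(X\cup\xi)}-Q_{d_v(\xi)}}{1-Q_{d_v(\xi)}},
$$
which is submodular by concavity. Take $f_v(X)=\mathbf 1\{d_v(X)\ge1\}$ on $D\cap\xi$, and $f_v=0$ on $A\cup B$. The indicator of touching $T$ is increasing and submodular, so (6) holds with $\kappa=1$.

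*Proof of (7).* By Harris, the probability that neither $U$ nor $X_0=\langle B\rangle_{D'}$ touches $T$ is at least $P(A\not\to_DT)P(B\not\to_DT)$. Condition on such values of $\xi,U,X_0$. The remaining thresholds are independent, each conditioned only to exceed some number.

Form $G$ and $F$ from $X_0$, and let $V$ be the complement of $(G\cup F)\setminus\xi$. By (8) and the definition of $\xi$, every $v\in\Omega\setminus(V\cup F)$ has $d_v(V)<\theta_v$. Also by (8), no site of $G\cap\xi$ is adjacent to $U\cup X_0$. The components of $V$ containing $A$ and $B$ therefore do not touch $T$.

Mark the sites of $F$. While a marked site has at least five neighbours in $V$, move it into $V$ and pass its mark to its neighbour in $\Omega\setminus V$, if there is one. Five neighbours form a connected arc that touches everything the site touches. So no components merge, and none begins to touch $T$.

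At the end there are at most two marked sites, each with at most four neighbours in $V$. The unmarked sites of $\Omega\setminus V$ have gained no neighbour in $V$. With probability at least $(1-Q_4)^2$ the marked sites have $\theta_v\ge5$, and then the growth of $A\cup B$ stays in $V$. ∎

**The shredding regime.** Let $\mathcal W_n(x)$ be the event $\partial\Lambda_{2n}(x)\to\Lambda_n(x)$ with $D=\Omega=\Lambda_{2n-1}(x)$, and let $w(n)$ be its probability. In a bundle with no notch inside $\Lambda_{2n-1}(x)$, any broken path from $\Lambda_n(x)$ to $\partial\Lambda_{2n}(x)$ forces $\mathcal W_n(x)$.

Consider the hexagons $\Lambda_n(x)$ whose centres have coordinates divisible by $n$. A large crack of $S$ fibres meets a connected family of at least $S/|\Lambda_n|$ of them. The event $\mathcal W_n(x)$ holds for all but boundedly many of these, and a fixed fraction of those events are independent. Counting lattice animals gives an absolute $\epsilon_0>0$ such that $w(n)<\epsilon_0$, for a single $n$, implies exponential decay in $S$. Define
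$$
\Gamma_c=\inf\{\Gamma\in I:\ w(n)\ge\epsilon_0\text{ for all }n\}.
$$
If $Q_6<1/5$, counting self-avoiding paths gives $w(n)\to0$. Thus (H2) places $\Gamma_c$ inside $I$, and (i) follows. By continuity and monotonicity in $\Gamma$, $w(n)\ge\epsilon_0$ for all $n$ and all $\Gamma\ge\Gamma_c$.

For $s<n$, let $u(s,n)=P(\Lambda_s\to\partial\Lambda_n)$ with $D=\Omega=\Lambda_{4n}$. Cut $\partial\Lambda_{2n}$ into $M=\lceil12n/s\rceil$ consecutive arcs of at most $s$ sites. Adding the arcs one at a time, Lemma 1 gives
$$
w(n)\le M\,u(s,n)^\kappa,\qquad 1-w(n)\ge\big[(1-Q_4)^2(1-u(s,n))\big]^M. \tag{9}
$$

**Circuits at every scale.** The next lemma is an estimate of Russo–Seymour–Welsh type. The alternative in its third step adapts the cascading argument of Köhler-Schindler and Tassion [19] for undirected percolation.

**Lemma 2.** *There are $c>0$ and an integer $\lambda$ such that the following holds for all $\Gamma\ge\Gamma_c$ and $s\ge1$. There is an increasing event $\mathcal R_s$ of probability at least $c$, determined by the annulus $\Lambda_{\lambda s}\setminus\Lambda_s$. On $\mathcal R_s$, if a connected set $Y$ touches $\Lambda_s$ and leaves $\Lambda_{\lambda s}$, then its growth, with $D=\Omega$ equal to the annulus, contains a circuit in the annulus around $\Lambda_s$.*

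*Proof.* It suffices to work at $\Gamma_c$. For $m\ge1$ set
$$
\sigma=\{(a,0):|a|\le m\},\qquad T^\pm=\{(a,0):\pm a\ge4m\},\qquad T=\{b=1900m\},
$$
and take $\Omega=\Lambda_{8000m}$ and $D=\Omega\cap\{b>0\}$. Call $\sigma\to_DT^+$ a *bridge*, and let $g(m)$ be its probability. Since $p_1>0$, we have $g(1)>0$.

*Step 1: a short segment reaches far.* Put $n=2000m$ and cut $\partial\Lambda_{2n}$ into $24000$ straight segments of $m$ sites. By (6), the growth of one of them touches $\Lambda_n$ with probability at least $c_1=(\epsilon_0/24000)^{1/\kappa}$. Move that segment into $\sigma$, with one site at the origin and the hexagon above it. This gives
$$
P(\sigma\to_DT)\ge c_1\quad\text{for all }m. \tag{10}
$$

*Step 2: bridges make circuits.* Put $r=8000m$. On each of the four lines $a=\pm3r$, $b=\pm3r$, require bridges in both directions, on the side away from the origin. Centre them at all points whose other coordinate is a multiple of $m$ in $[-7r,7r]$. This is a fixed number $M_0$ of increasing events, determined by $\Lambda_{11r}\setminus\Lambda_r$. They all hold with probability at least $g(m)^{M_0}$.

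Let $Y$ touch $\Lambda_r$ and leave $\Lambda_{11r}$. Then it leaves the rhombus $|a|,|b|\le4r$. By symmetry we may suppose that it contains a path across the strip $3r<b\le4r+1$ with $|a|\le4r+1$. Let $X$ be the growth of this path in the union of the domains of that line's bridges. Let $(a_0,3r+1)$ be the rightmost site of $X$ in row $3r+1$.

Suppose that $a_0<6r$, and choose $j$ with $(j+1)m\le a_0<(j+2)m$. A path in $X$ from $(a_0,3r+1)$ to row $4r+1$ separates the source of the rightward bridge centred at $jm$ from its target. By the cut rule $X$ touches that target, contradicting the choice of $a_0$.

So $X$ extends along the strip to $a\ge6r$, and likewise to $a\le-6r$. It therefore crosses the two adjacent strips. The argument applies to these, and then to the fourth strip. The four long crossings contain a circuit around $\Lambda_r$.

*Step 3: bridges persist.* Put $c_2=(c_1/2)^{1/\kappa}$ and $c_3=\min\{g(1),\,c_1c_2^2/64\}$. Suppose that $g(k)\ge c_3$, and now put $r=8000k$. We examine the scales $m=30r,30^2r,\dots$ for as long as $g(m)<c_3$. We shall show that each satisfies $g(m)\ge c_4$, where $c_4>0$ does not depend on $k$ or $m$.

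Let $E_m$ be the event $\Lambda_r\to\{b=60m\}$, with $\Omega=\Lambda_{300m}$ and domain $\Lambda_{300m}\cap\{b>-m\}$. The induction hypothesis is $P(E_m)\ge c_2$. For $m=30r$ it follows from (10) at scale $r$.

Consider the rhombus
$$
-30m<a<10m,\qquad -10m<a+b<30m.
$$
It lies in $\Lambda_{60m}$ and does not touch row $60m$. By the exit rule, on $E_m$ the growth inside it touches one of its four sides at a site with $b>-m$. Such a site is far from the foot of the perpendicular from the origin to the line of that side:

- On $a=10m$ the foot is $(10m,-5m)$, and the site is more than $4m$ from it.
- On $a+b=30m$ the foot is $(15m,15m)$. The site has $a\le10m$, so it is at least $5m$ from it.
- The other two sides are mirror images of these.

One side is touched in this way with probability at least $c_2/4$. Map its line to row $0$, its foot to the origin, and the rhombus into $\{b>0\}$. Then $\Lambda_r$ becomes $Z=\Lambda_r(x)$, where $x$ lies directly above the origin in row $10m$ or $30m$. Let $D_0=\Lambda_{90m}\cap\{b>0\}$, and return to $\Omega=\Lambda_{8000m}$. By mirror symmetry,
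$$
P(Z\to_{D_0}T^+)=P(Z\to_{D_0}T^-)\ge c_2/4. \tag{11}
$$

On the event $\sigma\to_{D\setminus Z}T$, the growth of $\sigma$ contains a path that avoids $Z$ and leaves $D_0$. Within $D_0$ this path separates $T^+$ from $T^-$, so it separates $Z$ from one of them. If both events in (11) also hold, the cut rule gives $\sigma\to_DT^+$ or $\sigma\to_DT^-$. By Harris,
$$
2g(m)\ge(c_2/4)^2\,P(\sigma\to_{D\setminus Z}T).
$$
Since $g(m)<c_3$, we obtain $P(\sigma\to_{D\setminus Z}T)<c_1/2$. Comparison with (10) has two consequences.

First, $\sigma\to_DT$ implies $\sigma\cup Z\to_{D\setminus Z}T$, so (6) gives $P(Z\to_{D\setminus Z}T)\ge c_2$. Translated by $-x$, this event implies $E_{30m}$. The induction thus continues with the same constant.

Second, the exit rule gives $P(\sigma\to_DZ)\ge c_1/2$. Suppose that this event holds, together with the event of Step 2 at scale $k$ centred at $x$. Then the growth of $\sigma$ contains a circuit around $Z$. If also $Z\to_{D_0}T^+$, the cut rule gives a bridge. Hence
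$$
g(m)\ge c_4:=\frac{c_1}2\,c_3^{M_0}\,\frac{c_2}4.
$$

Start with $k=1$, and restart with $k=m$ whenever a scale with $g(m)\ge c_3$ appears. This produces an unbounded sequence of scales, with consecutive ratios at most $240000$, along which $g\ge\min(c_3,c_4)$. Apply Step 2 at the first of them with $8000m\ge s$. The lemma follows with $\lambda=11\cdot240000$. ∎

The lower bounds in (4) now follow. By (9), $u(s,3\lambda^2s)\ge c$. For $s=m,\lambda m,\lambda^2m,\dots$ up to $n$, require $\mathcal R_s$ and $\Lambda_s\to\partial\Lambda_{3\lambda^2s}$. The crack of the notch $\Lambda_m$ crosses the next annulus and acquires a circuit there. By the cut rule it then crosses the following annulus, and so on.

Harris gives $\pi(m,n)\ge c(m/n)^{\alpha_1}$ for all $\Gamma\ge\Gamma_c$. Requiring also $\theta_v\le1$ on $\partial\Lambda_1$ shows that $\mathcal C$ reaches $\partial\Lambda_n$ with probability at least $cn^{-\alpha_1}$.

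**The critical point.** Fix $\Gamma_1>\Gamma_c$ in $I$. We use circuits in many annuli to make an event highly probable, as in [20].

**Lemma 3.** *There are $\epsilon_1>0$ and $n_0$ with the following property. If $\Gamma\in[\Gamma_c,\Gamma_1]$, $n\ge n_0$ and $w(n)>1-2\epsilon_1$, then $\rho(\Gamma)\ge cn^{-\alpha_1}$, and $\rho(\Gamma')>0$ for some $\Gamma'<\Gamma$.*

*Proof.* Let $\eta$ be a small absolute constant. Choose $\ell$ so that at least one of the independent events $\mathcal R_s,\mathcal R_{\lambda s},\dots,\mathcal R_{\lambda^{\ell-1}s}$ holds with probability above $1-\eta$, for every $s$. Put $n_0=3\lambda^\ell$ and $s=\lfloor n/n_0\rfloor$.

The number $M$ in (9) is then bounded, so $u(s,n)$ is arbitrarily close to $1$ when $\epsilon_1$ is small. Cover $\partial\Lambda_n$ by at most $M$ hexagons $\Lambda_s(y)$ with $y\in\partial\Lambda_n$. By Harris, for small enough $\epsilon_1$ one of them satisfies
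$$
P(\Lambda_s\not\to\Lambda_s(y))\le(1-u(s,n))^{1/M}<\eta.
$$

Call the directed bond $(0,y)$ open if $\Lambda_s\to\Lambda_s(y)$ and one of the $\ell$ events above holds around $y$. The rotations of $y$ by multiples of $60^\circ$ generate a coarse triangular lattice, and we define its open bonds by symmetry. Each is open with probability above $1-2\eta$, and the range of dependence is an absolute number of coarse spacings. For small $\eta$, the Peierls argument gives an infinite open path from the origin with probability at least $1/2$.

Suppose that $\mathcal C$ contains a circuit around $\Lambda_s(z)$ within $\Lambda_{n/3}(z)$, and that $(z,z')$ is open. The cut rule and Lemma 2 give such a circuit around $z'$. An initial circuit exists if $\mathcal C$ reaches $\partial\Lambda_n$ and $\mathcal R_s$ holds. Harris now gives $\rho\ge cn^{-\alpha_1}$.

The bond probability is continuous in $\Gamma$, so it still exceeds $1-2\eta$ at some $\Gamma'<\Gamma$. There the initial circuit has positive probability because $p_1>0$. ∎

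Since $\rho=0$ below $\Gamma_c$, Lemma 3 implies that at $\Gamma_c$
$$
\epsilon_0\le w(n)\le1-2\epsilon_1\quad\text{for all }n\ge n_0. \tag{12}
$$

Let the *barrier* $\mathcal B_s$ be the event that $\mathcal W_s(x)$ fails at all 24 sites $x\in\partial\Lambda_{4s}$ whose coordinates are divisible by $s$. It is determined by $\Lambda_{6s}\setminus\Lambda_{2s}$ and has probability at least $(1-w(s))^{24}$. On $\mathcal B_s$, no broken path joins $\Lambda_{2s}$ to $\partial\Lambda_{6s}$, whatever notches lie outside that annulus.

Barriers at scales $s,3s,9s,\dots$ are independent. By (12), $\pi(m,n)\le C(m/n)^{\alpha_2}$ at $\Gamma_c$. A crack of $S$ fibres has radius at least of order $\sqrt S$, so this completes (ii).

**The catastrophic regime.** By (H1), the probability of an event determined by $\Lambda_n$ changes by at most $Cn^2(\Gamma-\Gamma_c)$ between $\Gamma_c$ and $\Gamma\le\Gamma_1$. Hence the probability that none of the barriers $\mathcal B_{3^in_0}$ inside $\Lambda_n$ occurs is at most
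$$
Cn^{-\alpha_2}+Cn^2(\Gamma-\Gamma_c).
$$
This bounds $\rho$. It also bounds the density in (iii), because the same local event around $x$ becomes independent of $\{|\mathcal C|=\infty\}$ as $|x|\to\infty$. Optimizing over $n$ gives the upper bounds, with $\beta_2=\alpha_2/(2+\alpha_2)$.

For the lower bound we need $w(n)$ to rise quickly with $\Gamma$.

**Lemma 4.** *There is $\gamma>0$ with the following property. If $\Gamma\in[\Gamma_c,\Gamma_1]$, $n\ge n_0$ and $w(s)\le1-\epsilon_1$ for all $n_0\le s\le n$, then $dw(n)/d\Gamma\ge cn^\gamma$ wherever the $Q_k$ are differentiable.*

*Proof.* Regard the whole exterior of $\Lambda_{2n-1}$ as a notch. Let $f$ be the indicator that its crack touches $\Lambda_n$, so that $Ef=w(n)$. Let $\mathcal I(O)$ be the probability that $f$ changes when the thresholds in $O$ are resampled. This is subadditive over disjoint sets. For the whole lattice it equals $2w(n)(1-w(n))\ge2\epsilon_0\epsilon_1$.

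Let $n_0\le s\le n/(20\lambda)$, and let $z$ be any site. We claim that there is a *screening* event of probability at least $c$, determined by $\Lambda_{6\lambda s}(z)\setminus\Lambda_{2s}(z)$, on which $f$ does not depend on the thresholds in $\Lambda_{2s}(z)$.

If $\Lambda_{6s}(z)$ misses the notch, take $\mathcal B_s$ around $z$. The crack of the notch then avoids $\Lambda_{2s}(z)$ for all values of the thresholds there. Being produced by its own fibres, it is the same for all of them.

Otherwise take $\mathcal R_{6s}$ around $z$. The notch then produces a circuit around $\Lambda_{6s}(z)$, connected to it and determined by the annulus. Fibres outside a broken circuit are unaffected by those inside, and $\Lambda_{n+1}$ lies outside. This proves the claim.

Tile the lattice by $s\times s$ rhombic blocks, and put $\mu=14\lambda+1$. Let $O$ be a block and $\hat O$ the $\mu\times\mu$ array of blocks centred on it. For $z\in O$ we have $O\subset\Lambda_{2s}(z)$, and the screening event is determined by $\hat O\setminus O$. Then
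$$
\mathcal I(\hat O)\le\mathcal I(\hat O\setminus O)+(1-c)\,\mathcal I(O). \tag{13}
$$

This is the two-block case of the argument in [21]. Write the old and new thresholds on $(O,\hat O\setminus O)$ as $(x,x')$ and $(y,y')$. If $x'$ screens, a change means $f(y,x')\ne f(y,y')$, and replacing $y$ by $x$ does not alter the probability of this. If $x'$ does not screen, a change requires $f(x,x')\ne f(x,y')$ or $f(x,y')\ne f(y,y')$. The last event is independent of $x'$. Adding the two cases gives (13).

There are $\mu^2$ ways to group the tiling into a periodic tiling by arrays, and each block is central in exactly one of them. By (13), some grouping multiplies the sum of $\mathcal I$ over tiles by at most $1-c/\mu^2$. Starting from $s=n_0$, we can do this at least $\log_\mu n-C$ times. The final sum is still at least $2\epsilon_0\epsilon_1$, so
$$
\sum_v\mathcal I(\{v\})\ge cn^\gamma.
$$

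Given the other thresholds, $f$ is either constant in $\theta_v$ or equal to $\mathbf 1\{\theta_v\le k\}$ for some $k$. In the second case $v$ contributes $Q_k'$ to the derivative and $2Q_k(1-Q_k)$ to $\mathcal I(\{v\})$. Now apply (H1). ∎

Define the correlation length $L(\Gamma)$ as the least $n\ge n_0$ with $w(n)>1-\epsilon_1$. For $n_0\le n<L(\Gamma)$, Lemma 4 applies throughout $[\Gamma_c,\Gamma]$, and integration gives $cn^\gamma(\Gamma-\Gamma_c)\le1$. On the other hand, (12) gives $\epsilon_1\le CL^2(\Gamma-\Gamma_c)$. Therefore
$$
c(\Gamma-\Gamma_c)^{-1/2}\le L(\Gamma)\le C(\Gamma-\Gamma_c)^{-1/\gamma}. \tag{14}
$$
Lemma 3 with $n=L(\Gamma)$ gives the lower bound in (5), with $\beta_1=\alpha_1/\gamma$. Since $\rho$ is nondecreasing, this completes (iii).

**The total damage.** Let $\phi$ be the probability that the origin breaks in the unnotched bundle. Let $\phi_n^-$ and $\phi_n^+$ be the same probability when the exterior of $\Lambda_n$ is unbreakable and when it is a notch, respectively. These are continuous in $\Gamma$, and $\phi_n^-\le\phi\le\phi_n^+$. It suffices to show that $\phi_n^+-\phi_n^-\to0$ at each $\Gamma$.

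The two states of the origin can differ only if it lies in the crack of the exterior. For $\Gamma\le\Gamma_c$, barriers exclude this with probability tending to one.

For $\Gamma>\Gamma_c$, an infinite crack exists with probability at least $p_0\rho>0$, and hence almost surely by ergodicity. Infinitely many of the events $\mathcal R_{\lambda^i}$ occur, so a broken circuit surrounds the origin. Its rupture involves finitely many fibres, so for large $n$ it breaks under both boundary conditions. The two states then agree inside it. This proves (iv), and the theorem. ∎

We return to the fibre bundle. For each $q$, the comparison with bond percolation gives $0<\Gamma_c(q)\le12\sin(\pi/18)<2.09$. An infinite crack can form in the first load step exactly when $\delta_0e^{(\delta_0^2-1)/t}>\Gamma_c(q)$, where $\delta_0$ is the initial strain. The boundary between the regimes proposed in [4],
$$
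t_c=\frac{\delta_0^2-1}{\ln\Gamma_c(q)-\ln\delta_0}, \tag{15}
$$
is therefore a line of second-order transitions, and (4) holds at each of its points.

## IV. CONCLUSIONS

We have proved that the shredding and catastrophic regimes meet at a single critical point, where the order parameter vanishes continuously and the correlation length diverges. Crack sizes, the order parameter and the correlation length all obey power-law bounds from both sides. The reason cooperation cannot produce a jump is planar: two cracks can combine towards a given target through at most two fibres at a time.

The theorem holds for every rule satisfying (H1)–(H3). Part (iv) shows that the infinite-volume magnetization curve of the zero-temperature Gaussian RFIM on the triangular lattice is continuous for every $R>0$. Jumps seen in simulations of that model must therefore disappear as the size grows.

We have not proved that the exponents exist or equal those of ordinary percolation, as [4] and [8] find numerically. The exponents in our bounds are far from those values. Nor have we tested the estimate $\Gamma_c\approx1.733$ of [4], which may depend on $q$ and on the order of the tests.
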